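\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\X{\mathbb X}
\newcommand\T{\mathcal T}
\newcommand\W{\mathcal W}
\newcommand\Q{\mathcal Q}
\newcommand\B{\mathcal B}
\newcommand\cH{\mathcal H}
\newcommand\cZ{\mathcal Z}
\newcommand\cC{\mathcal C}
\newcommand\sP{\mathsf P}
\newcommand\sR{\mathsf R}
\newcommand\sF{\mathsf F}
\newcommand\sv{\mathsf v}
\newcommand\sw{\mathsf w}
\newcommand\bn{{\mathbf n}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Blowup for Navier-Stokes with reweighted triads]{Self-similar blowup for the three-dimensional Navier-Stokes equation with reweighted triads}
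\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiply each Fourier triad interaction of the Navier-Stokes equation on $\R^3$ by a weight $m$ depending only on the shape of the triangle. The new nonlinearity is invariant under translations, rotations and scaling, and conserves energy and helicity. For every $\eps>0$ we find a smooth weight with $|m-1|\le\eps$, and a smooth, compactly supported, axisymmetric, swirl-free datum, whose solution blows up in finite time with no force. The same holds with dissipation $|D|^\gamma$, $1<\gamma<5/2$. For a second weight we find an explicit backward self-similar solution of finite energy, and a compactly supported datum whose solution blows up with bounded $\dot H^{1/2}$ norm. Both nonlinearities are averaged Euler operators in the sense of Tao, with no averaging over rotations or dilations. Both conclusions are false for the true Navier-Stokes equation.
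\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}

This paper strengthens Tao's blowup theorem for averaged Navier-Stokes equations. We show that the averaged nonlinearity can keep all the symmetries of the true one, with coupling constants within a factor $1\pm\eps$ of the true values. We also show that an averaged equation can blow up while a critical norm stays bounded.

Let $P$ be the Leray projection and $B(u,v):=-\frac12P[(u\cdot\nabla)v+(v\cdot\nabla)u]$, so that the Navier-Stokes equation for a divergence-free field on $\R^3$ is $\partial_tu=\Delta u+B(u,u)$. Following \cite{tao}, an \emph{averaged Euler bilinear operator} is an operator of the form
\[
\langle\tilde B(u,v),w\rangle=\mathbb E\,\langle B(A_1u,A_2v),A_3w\rangle .
\]
Here $A_j$ is the composition of a random real Fourier multiplier $m_j(D)$, a random rotation, and a random dilation with ratio in a fixed compact subset of $(0,\infty)$. One requires $\mathbb E\prod_j\sup_\xi|\xi|^{k_j}|\nabla^{k_j}m_j(\xi)|<\infty$ for all $k_1,k_2,k_3$.

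Theorem 1.5 of \cite{tao} gives a symmetric $\tilde B$ with $\langle\tilde B(u,u),u\rangle=0$, and a Schwartz datum for which $\partial_tu=\Delta u+\tilde B(u,u)$ has no global mild $H^{10}$ solution. That operator is built from wavelets centred at the origin. It has neither translation nor rotation invariance, and the critical norms of the solution diverge. Tao suggests that the dilations should be removable. He leaves open whether the theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ess}, that a solution bounded in $L^3$ cannot blow up, extends to averaged equations.

We recall the closest later work. Coiculescu \cite{coi} carried Tao's construction over to dissipation $|D|^\gamma$ for all $0<\gamma<5/2$. Jin and Zhou \cite{jz} gave a simpler model in dimensions five and higher. Miller \cite{miller} proved blowup for a Fourier-restricted equation on $\mathbb T^3$ when $\gamma<\log3/(3\log2)\approx0.53$. For shell models see \cite{pal,cdp}. For the true equation, blowup with a smooth force was announced by OpenAI \cite{oai}; see also \cite{lr}. According to \cite[\S10.4]{ai}, Alp\"oge and Buckmaster have announced discretely self-similar blowup without a force. We know that work only through this account. If confirmed, it gives Tao's theorem with $\tilde B=B$. We use none of these results, and our theorems do not follow from blowup for the true equation, since their conclusions fail for it.

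We now describe our operators. Let
\[
\T:=\{(\rho_1,\rho_2,\rho_3):\ \rho_1+\rho_2+\rho_3=1,\ 0<\rho_j<1/2\}
\]
be the space of shapes of non-degenerate triangles. We regard functions on $\T$ as functions of three side lengths, homogeneous of degree zero. A \emph{weight} is a bounded smooth function $m:\T\to\R$ that is symmetric in its arguments. With the convention $u(x)=\int\hat u(\xi)e^{ix\cdot\xi}d\xi$, put
\[
\widehat{B_m(u,v)}(\xi):=-\frac i2P_\xi\int_{\R^3}m(|\eta|,|\xi-\eta|,|\xi|)\big[(\xi\cdot\hat u(\eta))\hat v(\xi-\eta)+(\xi\cdot\hat v(\xi-\eta))\hat u(\eta)\big]d\eta,
\]
where $P_\xi$ is the projection to $\xi^\perp$. Thus $B_1=B$. We study
\begin{equation}\label{eq}
\partial_tu=-|D|^\gamma u+B_m(u,u).
\end{equation}
The operator $B_m$ is symmetric, commutes with all isometries of $\R^3$, and scales like $B$ under all dilations. Energy and helicity are conserved triad by triad (see e.g.\ \cite{wal}, and \cite{bt} for another model that exploits this), so
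\[
\langle B_m(u,u),u\rangle=\langle B_m(u,u),\curl u\rangle=0 .
\]

\begin{theorem}[Blowup with weights close to one]\label{main}
Let $1<\gamma<5/2$ and $\eps>0$. There are a weight $m$ with
\[
m-1\in C_c^\infty(\T),\qquad\sup|m-1|\le\eps,
\]
a divergence-free, axisymmetric, swirl-free $u_0\in C_c^\infty(\R^3)$, and a time $T_*<\infty$, such that the mild solution of \eqref{eq} with datum $u_0$ lies in $C([0,T_*);H^k)$ for all $k$ and
\[
\|u(t)\|_{L^\infty}\asymp(T_*-t)^{-1+1/\gamma}\qquad\text{as }t\to T_* .
\]
Moreover $B_m$ is an averaged Euler bilinear operator whose rotations and dilations are trivial.
\end{theorem}

The case $\gamma=2$ contains \cite[Theorem 1.5]{tao}. Interactions between widely separated frequencies are unchanged, so Galilean invariance is retained as well.

For the second theorem let $0<\gamma<5/2$, $S:=\operatorname{diag}(-1,-1,2)$, and
\begin{equation}\label{beta}
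\beta:=\frac{\Gamma(9+\gamma)}{2^\gamma\,8!\,(\frac52-\gamma)},\qquad\lambda(t):=(1-\beta\gamma t)^{-1/\gamma},\qquad
\mathcal U(y):=8\pi\curl\curl\big(S\nabla(1+|y|^2)^{-2}\big).
\end{equation}
The field $\mathcal U$ is non-zero and lies in every $H^k$.

\begin{theorem}[Blowup with bounded critical norm]\label{leray}
For each $0<\gamma<5/2$ there is a weight $m_*$ for which $\lambda(t)^{\gamma-1}\mathcal U(\lambda(t)x)$ solves \eqref{eq} on $0\le t<T_*:=1/(\beta\gamma)$.

When $\gamma=2$, $B_{m_*}$ is an averaged Euler bilinear operator whose rotations and dilations are trivial. In this case there is also a divergence-free $u_0\in C_c^\infty(\R^3)$ whose solution is smooth on $[0,T_*)$ and satisfies
\[
\sup_{t<T_*}\|u(t)\|_{\dot H^{1/2}}<\infty,\qquad\lim_{t\to T_*}\|u(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

Since $\dot H^{1/2}\subset L^3$, the theorem of \cite{ess} does not extend to averaged equations. Nor does the theorem of Ne\v cas, R\r u\v zi\v cka and \v Sver\'ak \cite{nrs} excluding self-similar profiles in $L^3$.

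Two of the restrictions above are necessary. One cannot take $\eps=0$ in Theorem \ref{main} when $\gamma=2$, because axisymmetric swirl-free Navier-Stokes flows are globally regular \cite{lad,uy}. One cannot take $\gamma\ge5/2$, because the regularity proof of Lions \cite{lions} uses only the energy identity and the size of the symbol.

\subsection{Overview of proof}

We choose the solution first and then solve for the nonlinearity, as Tao did for wave systems in \cite{tao-wave}. The profile $\mathcal U$ has radial Fourier factor $r^3e^{-r}$, so its self-interaction is a Laplace transform in the perimeter of the triad. The profile equation therefore prescribes two marginals of $m_*$. The Fredholm alternative and a functional equation show that energy conservation is the only obstruction to finding such a weight. This gives Theorem \ref{leray}.

For Theorem \ref{main} we look for $u=\sum_n|D|^{iNn}w_n$ with $N$ large and each $w_n$ self-similar. (Multipliers of imaginary order are used to localise triads in \cite[\S3.3]{tao}.) The true nonlinearity oscillates on such fields and nearly cancels. A small oscillating correction to the weight resonates with them, and in the limit $N\to\infty$ it produces a system for the $w_n$ with coefficients of our choosing. Copies of $\mathcal U$ solve one such system. The main work is to choose the system so that this solution survives perturbation, which we do by minimising the dimension of a cokernel.

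Compactly supported data come from a stable manifold of finite codimension. This is a standard device in blowup problems; see e.g.\ \cite{mrrs}.

\subsection{Can the two theorems be combined?}

The natural common strengthening would be blowup with bounded critical norm for weights arbitrarily close to $1$. We do not prove this. The self-similar solutions behind Theorem \ref{main} may have a scale-invariant tail at spatial infinity, and removing it takes infinitely many conditions. Also, the closeness in Theorem \ref{main} is only in the supremum norm: the derivatives of our weight are large, and we do not know whether $m-1$ can be small in $C^\infty$. We do not treat $\gamma\le1$ in Theorem \ref{main}, and we do not claim that either blowup is stable.

\section{Notation}

We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$, and $X\asymp Y$ for $X\lesssim Y\lesssim X$. The pairing $\langle f,g\rangle=\int_{\R^3}f\cdot g$ is complex bilinear. Frequencies are written $\xi=r\omega$ with $\omega\in S^2$.

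The third side of a triangle always carries the output frequency. For a shape $s\in\T$ we put
\[
s_1=\rho_1/\rho_3,\quad s_2=\rho_2/\rho_3,\quad\sigma=s_1+s_2,\quad\tau=s_1-s_2,\quad p=s_1s_2 .
\]
Then $\T=\{\sigma>1,\ |\tau|<1\}$ and $\rho_3=1/(1+\sigma)$. In the triangle with sides $s_1,s_2,1$, let $h$ be the height over the third side, and let $c_j,\nu_j$ be the cosine and sine of the angle between the $j$-th and third sides:
\begin{equation}\label{cos}
c_1=\frac{1+\sigma\tau}{\sigma+\tau},\quad c_2=\frac{1-\sigma\tau}{\sigma-\tau},\quad\nu_j=\frac h{s_j},\quad 4h^2=(\sigma^2-1)(1-\tau^2).
\end{equation}

A vector field is \emph{admissible} if it is equivariant under $-I$ and under all orthogonal maps fixing $e_3$. Such a field is odd, axisymmetric and swirl-free, and $B_m$ preserves the class. Admissible tangent fields on $S^2$ have an orthogonal basis $Y_2,Y_4,Y_6,\dots$, where $Y_\ell$ is a real multiple of the spherical gradient of the Legendre polynomial of degree $\ell$ in $\omega_3$. We normalise
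\[
Y_2:=P_\omega S\omega,\qquad Y_4:=(\tfrac72\,\omega\cdot S\omega-1)Y_2 .
\]
Finally put $F(r):=r^3e^{-r}$ and $U(r\omega):=F(r)Y_2(\omega)$, so that $\hat{\mathcal U}=iU$.

\section{Weighted operators are averaged operators}

\begin{proposition}\label{avg}
Let $m$ be a weight and $C$ a constant. Suppose that $m-C$ extends smoothly to $\overline\T$ minus its three corners, and that near the corner $\rho_3=0$ it is $\sigma^{-2}$ times a function of $(1/\sigma,\tau)$ that is smooth up to the boundary. Then $B_m$ is an averaged Euler bilinear operator whose rotations and dilations are trivial.
\end{proposition}

\begin{proof}
We view $m-C$ as a function on $\xi_1+\xi_2+\xi_3=0$, with $\xi_j=r_j\omega_j$. A smooth partition of unity in the ratios of the $r_j$ splits it into a piece on which these are comparable, and three pieces on which one of them is small. The first piece is the restriction of a $C_c^\infty$ function of $(\log s_1,\log s_2)$.

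Consider the piece on which $r_3$ is small. On the constraint set,
\[
\tau=\frac{(r_2\omega_2-r_1\omega_1)\cdot\omega_3}{r_1+r_2}.
\]
Hence the dyadic part where $r_3/r_1\asymp2^{-j}$ is the restriction of
\[
2^{-2j}\Phi_j\big(\log(r_2/r_1),\log(2^jr_3/r_1),\omega_1,\omega_2,\omega_3\big),
\]
with the $\Phi_j$ in a bounded subset of $C_c^\infty(\R^{11})$. The other two pieces are similar.

By Fourier inversion, $m$ is the integral of $\prod_kr_k^{it_k}e^{iy_k\cdot\omega_k}$ against a complex measure in $(t,y)$ with all moments finite. Each factor is a multiplier of order zero whose seminorms grow polynomially in $(t,y)$. As in \cite[\S3.1]{tao}, we split each multiplier into two real ones, take the real part of the resulting identity, and normalise the measure.
\end{proof}

\section{Reduction to a profile equation}

\subsection{The equation in Fourier space}

If $\hat u=if$ and $\hat v=ig$, then $\widehat{B_m(u,v)}=iQ_m(f,g)$. Here, for any bounded $\mu:\T\to\C$, bipolar coordinates give
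\begin{gather}
Q_\mu(f,g)=\int_\T\mu(s)Q^s(f,g)\,d\sigma d\tau,\qquad Q^s(f,g)(r\omega)=\pi r^4p\,\B_s\big(f(s_1r\,\cdot),g(s_2r\,\cdot)\big)(\omega),\label{Q}\\
\B_s(Y,Y')(\omega)=\tfrac12\Av_eP_\omega\big[(\omega\cdot Y(\theta_1))Y'(\theta_2)+(\omega\cdot Y'(\theta_2))Y(\theta_1)\big].\notag
\end{gather}
The average is over unit vectors $e\perp\omega$, and $\theta_1=c_1\omega+\nu_1e$, $\theta_2=c_2\omega-\nu_2e$. For odd fields with $\xi\cdot f_j(\xi)=0$ we have
\begin{equation}\label{cyc}
\langle Q_\mu(f_1,f_2),f_3\rangle=\frac12\int_{\xi_1+\xi_2+\xi_3=0}\mu\,\big[(\xi_3\cdot f_1)(f_2\cdot f_3)+(\xi_3\cdot f_2)(f_1\cdot f_3)\big],
\end{equation}
with $f_j$ evaluated at $\xi_j$. The three cyclic permutations of the bracket sum to zero. We call this the \emph{energy cancellation}.

Since $\dot\lambda=\beta\lambda^{\gamma+1}$, the field $\hat u=i\lambda^{\gamma-4}f(\xi/\lambda)$ solves \eqref{eq} when
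\begin{equation}\label{prof}
Lf=Q_m(f,f),\qquad L:=r^\gamma-\beta(4-\gamma+r\partial_r).
\end{equation}
We have
\begin{equation}\label{adj}
L+L^*=2r^\gamma-\beta(5-2\gamma),
\end{equation}
and $\beta$ was chosen in \eqref{beta} to make $\langle LU,U\rangle=0$.

\subsection{Compactly supported data}

Let $\gamma>1$, and let $\W$ be the space of real, admissible, divergence-free fields with $\|u\|_\W:=\|\hat u\|_{L^1}<\infty$. Young's inequality gives
\begin{equation}\label{loc}
\|e^{-t|D|^\gamma}B_m(u,v)\|_\W\lesssim t^{-1/\gamma}\|u\|_\W\|v\|_\W,\qquad\|e^{-t|D|^\gamma}B_m(u,u)\|_{H^k}\lesssim t^{-1/\gamma}\|u\|_\W\|u\|_{H^k}.
\end{equation}
So \eqref{eq} is locally well posed in $\W$, with smooth dependence on the data, and $H^k$ regularity persists. Uniqueness also holds without the symmetry assumption.

\begin{proposition}[Truncation]\label{trunc}
Let $\gamma>1$, and let $m$ be a weight that has a limit as $\min_j\rho_j\to0$. Let $u_*\in C([0,T_*);\W)$ be a non-zero mild solution such that
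\[
u_*(t_1,x)=\Lambda^{\gamma-1}u_*(0,\Lambda x),\qquad t_1=(1-\Lambda^{-\gamma})T_*,
\]
for some $\Lambda>1$. Then there are $u_0\in C_c^\infty\cap\W$ and $\alpha>0$ such that the solution $u$ with datum $u_0$ exists on $[0,T_*)$ and
\begin{equation}\label{close}
\|u(t)-u_*(t)\|_\W\lesssim(T_*-t)^{-1+1/\gamma+\alpha}.
\end{equation}
In particular $\|u(t)\|_{L^\infty}\asymp(T_*-t)^{-1+1/\gamma}$ as $t\to T_*$.
\end{proposition}

\begin{proof}
Let $\mathcal R$ send a datum $u(0)$ to $\Lambda^{1-\gamma}u(t_1,\cdot/\Lambda)$. This map is smooth near its fixed point $w=u_*(0)$. Write $\mathcal R(w+v)=w+Av+\mathcal G(v)$, with $A$ linear and $\mathcal G$ vanishing to second order.

For $t>0$ and $w'\in\W$, the map $v\mapsto e^{-t|D|^\gamma}B_m(w',v)$ is compact on $\W$. Indeed it has the form $\hat v\mapsto\int k(\cdot,\eta)\hat v(\eta)d\eta$, where $\eta\mapsto k(\cdot,\eta)\in L^1$ extends continuously to $\R^3\cup\{\infty\}$. (The hypothesis on $m$ is used at $\eta=0$.) This map depends continuously on $(t,w')$ in operator norm. By \eqref{loc} and approximation by step functions, the Duhamel term of the linearised flow is compact. Dilations are isometries of $\W$, so $A$ is a compact perturbation of an operator of norm at most $\Lambda^{1-\gamma}<1$.

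Choose $\vartheta\in(\Lambda^{1-\gamma},1)$ such that $A$ has no spectrum on $|z|=\vartheta$. Let $\Pi_-,\Pi_+$ be the spectral projections for the inside and outside of this circle; $\Pi_+$ has finite rank. For small $b\in\Pi_-\W$, the Lyapunov-Perron equation
\[
v_j=A^jb+\sum_{i<j}A^{j-1-i}\Pi_-\mathcal G(v_i)-\sum_{i\ge j}A^{j-1-i}\Pi_+\mathcal G(v_i)
\]
is solved by contraction in the norm $\sup_{j\geq0}\vartheta^{-j}\|v_j\|$. We obtain a continuous map $\Psi(b):=\Pi_+v_0=O(\|b\|^2)$ such that $\mathcal R^j(w+b+\Psi(b))=w+O(\vartheta^j)$.

The subspace $C_c^\infty\cap\W$ is dense: approximate by curls of Schwartz fields, cut off the potentials, and symmetrise. So there is a linear map $\iota:\Pi_+\W\to C_c^\infty\cap\W$ with $\Pi_+\iota=\mathrm{id}$, and there are arbitrarily small $v$ with $w+v\in C_c^\infty$. Brouwer's theorem, on a ball of radius $O(\|v\|)$, solves
\[
y=\Psi(\Pi_-(v+\iota y))-\Pi_+v .
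\]
Take $u_0=w+v+\iota y$. Undoing the scaling gives \eqref{close}. The last claim follows because $u_*$ is discretely self-similar and, by uniqueness, is non-zero at every time.
\end{proof}

\section{An explicit profile}

In this section $0<\gamma<5/2$. We solve $LU=Q_{m_*}(U,U)$ for the weight $m_*$.

\subsection{First step: computing the self-interaction}

For side lengths $(a,b,c)$ write $\sv=(a+b)^2$, $\sw=c^2$, $p=ab$, and define
\begin{align*}
\sP&:=\sv(\sv-\sw)-2(2\sv-\sw)p+2p^2=a^4+b^4-c^2(a^2+b^2),\\
\sR&:=\sv(\sv-\sw)(4\sv+\sw)p-(7\sv+\sw)(2\sv-\sw)p^2 .
\end{align*}
For every complex $(\sv,\sw)\ne(0,0)$ these are linearly independent polynomials in $p$.

\begin{lemma}\label{self}
We have $\B_s(Y_2,Y_2)=\kappa_2Y_2+\kappa_4Y_4$, where, at the side lengths $(s_1,s_2,1)$,
\[
\kappa_2=-\frac{3h^2}{28p^3}\sP,\qquad\kappa_4-\kappa_2=\frac{h^2}{32p^3}\big(2\sR-(\sv-1)(2\sv+3)\sP\big).
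\]
\end{lemma}

\begin{proof}
Fix $\omega$. Let $q=\omega\cdot S\omega$ and $y=Y_2(\omega)$, and let $\mathsf D$ be the trace-free part of the compression of $S$ to $\omega^\perp$. For a unit vector $\theta=c\omega+\nu e$,
\begin{align*}
\omega\cdot Y_2(\theta)&=\tfrac32c\nu^2q+\nu(1-2c^2)\,y\cdot e-c\nu^2\,e\cdot\mathsf De,\\
P_\omega Y_2(\theta)&=cy+\nu\mathsf De-\nu\big(\tfrac32c^2q+2c\nu\,y\cdot e+\nu^2e\cdot\mathsf De\big)e .
\end{align*}
The averages of $e\cdot\mathsf De$, $(y\cdot e)e$ and $(e\cdot\mathsf De)(y\cdot e)e$ are $0$, $y/2$ and $\mathsf Dy/4$. Hence $\B_s(Y_2,Y_2)=Jqy+J'\mathsf Dy$, with
\begin{align*}
J&=\tfrac34c_1c_2(\nu_1c_2-\nu_2c_1)^2+\tfrac38\nu_1\nu_2(c_1^2+c_2^2),\\
J'&=-\tfrac18\nu_1\nu_2\big(2-c_1^2-c_2^2-4c_1^2c_2^2-4c_1c_2\nu_1\nu_2\big).
\end{align*}
From $S^2=S+2I$ we get $\mathsf Dy=y-\frac12qy$. So $\kappa_2=\frac27(J+3J')$ and $\kappa_4-\kappa_2=-J'$. Substituting \eqref{cos} gives the stated formulas.
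\end{proof}

Define the marginals $I[\mu]=(I_2[\mu],I_4[\mu])$ by
\[
I_\ell[\mu](\sigma):=\int_{-1}^1\mu\,\kappa_\ell\,p^4\,d\tau .
\]
Since $F(s_1r)F(s_2r)=p^3r^6e^{-\sigma r}$, formula \eqref{Q} becomes
\begin{equation}\label{lap}
Q_\mu(U,U)=\pi r^{10}\int_1^\infty e^{-\sigma r}\big(I_2[\mu]Y_2+I_4[\mu]Y_4\big)d\sigma .
\end{equation}
In particular $\langle Q_\mu(U,U),U\rangle$ is a fixed non-zero multiple of $\mathfrak e(I[\mu])$, where
\[
\mathfrak e(g_2,g_4):=\int_1^\infty g_2(\sigma)(1+\sigma)^{-16}d\sigma .
\]

For each $\sigma$ the functions $\kappa_2,\kappa_4$ are even in $\tau$ and independent on $|\tau|<1/2$. The same is true of $\kappa_\ell/(\sigma-1)$ at $\sigma=1$. It is also true at $\sigma=\infty$, where the $\kappa_\ell$ are smooth in $1/\sigma$ and equal
\[
-\tfrac3{14}(1-\tau^2),\qquad\tfrac1{28}(1-\tau^2)(1+7\tau^2-28\tau^4).
\]
Multiplying by a bump function and inverting a Gram matrix, we obtain smooth $\chi_2,\chi_4$, even in $\tau$ and supported in $|\tau|\le1/2$, with
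\begin{equation}\label{chi}
I_\ell[\chi_{\ell'}]=1_{\ell=\ell'} .
\end{equation}
Moreover $(\sigma-1)\chi_\ell$ is smooth up to $\sigma=1$, and $\sigma^8\chi_\ell$ is smooth in $(1/\sigma,\tau)$ up to $\sigma=\infty$.

\subsection{Second step: energy is the only obstruction}

We need a classical fact about functional equations, in the style of Fr\'echet.

\begin{lemma}\label{poly}
Let $\partial_1,\partial_2,\partial_3$ be derivatives in three pairwise independent directions in the plane. If distributions $\sF_j$ on a convex open set satisfy $\sF_1+\sF_2+\sF_3=0$ and $\partial_j^k\sF_j=0$ for some $k$, then they are polynomials.
\end{lemma}

\begin{proof}
Both $\partial_3^k$ and $\partial_1^k\partial_2^k$ annihilate $\sF_3$. Two coprime homogeneous polynomials in two variables generate an ideal containing all monomials of high degree. So $\sF_3$ is a polynomial, and similarly for the others.
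\end{proof}

Let $I^{(j)}[\mu]$ denote the marginals of $\mu$ after the sides are relabelled cyclically to make side $j$ the third. The energy cancellation says that $\sum_j\mathfrak e(I^{(j)}[\mu])=0$.

\begin{lemma}\label{ann}
Let $\zeta_1,\zeta_2,\zeta_3$ be $\C^2$-valued distributions on $(1,\infty)$ such that $\sum_j\zeta_j(I^{(j)}[\mu])=0$ for all $\mu\in C_c^\infty(\T)$. Then $\zeta_1=\zeta_2=\zeta_3$, and this distribution is a multiple of $\mathfrak e$.
\end{lemma}

\begin{proof}
It suffices to show that the space of solutions is one-dimensional. Put $p_j=\rho_1\rho_2\rho_3/\rho_j$, and regard $\sP,\sR$ as polynomials in $(\rho,p)$ by setting $\sv=(1-\rho)^2$, $\sw=\rho^2$. By Lemma \ref{self}, the two measures $\kappa_\ell p^4d\sigma d\tau$ are obtained from
\[
(\mathrm{area})^2\rho_1\rho_2\rho_3\cdot(\sP,\sR)(\rho_3,p_3)\,d\rho_1d\rho_2
\]
by an invertible matrix depending smoothly on $\rho_3$. Cancelling the symmetric factor, the hypothesis becomes
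\begin{equation}\label{fe}
\sum_{j=1}^3\sF_j(\rho_j,p_j)=0,\qquad\sF_j=\phi_j(\rho)\sP+\psi_j(\rho)\sR,
\end{equation}
for distributions $\phi_j,\psi_j$ that determine the $\zeta_j$. One solution is $\phi_j=\rho^2$, $\psi_j=0$.

By Lemma \ref{poly} each $\sF_j$ is a polynomial. The $2\times2$ minors of the coefficients of $\sP,\sR$ in $p$ have no common complex zero, so $\phi_j,\psi_j$ are polynomials too. Thus \eqref{fe} holds on the whole plane $\sum\rho_j=1$.

\emph{The three functions agree.} Let $\mathsf G=\sF_1-\sF_2=\phi\sP+\psi\sR$. Exchanging $\rho_1,\rho_2$ in \eqref{fe} and subtracting shows that $\mathsf G(\rho_1,p_1)$ is symmetric in all three variables. So $\mathsf G$ is a polynomial in the elementary symmetric functions $p+\rho(1-\rho)$ and $\rho p$. Its total degree in these is at most two, because $\mathsf G$ is quadratic in $p$.

It follows that $\mathsf G(\rho,0)=\phi(\rho)(1-\rho)^2(1-2\rho)$ has degree at most four and is invariant under $\rho\mapsto1-\rho$. It is then also divisible by $\rho^2$, so $\phi=0$. The coefficient of $p^2$ has degree at most two in $\mathsf G$ and degree four in $\sR$, so $\psi=0$. By symmetry all the $\sF_j$ equal a single polynomial $\sF$, which we now write as $\phi\sP+\psi\sR$.

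\emph{A degree bound.} Give $\rho$ degree one and $p$ degree two. The leading parts of $\sP$ and $\sR$ are $2p^2-2\rho^2p$ and $-8\rho^4p^2$. So if $\sF\neq0$, it has degree $d=\max(\deg\phi+4,\deg\psi+8)$ and leading part $A\rho^{d-2}p+A'\rho^{d-4}p^2\neq0$. With $n=d-3$, the leading part of \eqref{fe} gives
\[
A\sum_j\rho_j^n+A'\rho_1\rho_2\rho_3\sum_j\rho_j^{n-3}=0\qquad\text{on }\sum_j\rho_j=0 .
\]
Suppose $n\ge8$. If $n$ is even, the point $(0,1,-1)$ gives $A=0$, and then $A'=0$. If $n$ is odd, the first order term along $(t,1,-1-t)$ gives $2A'=-nA$. The point $(1,1,-2)$ then gives $A\,(2-2^n+n(2+2^{n-3}))=0$, so again $A=A'=0$. Hence $\deg\phi\le6$ and $\deg\psi\le2$.

\emph{Two special lines.} Let $q=t(1-t)$. At $(0,t,1-t)$, equation \eqref{fe} reads
\[
\phi(0)(1-4q+2q^2)+\psi(0)(4q-14q^2)+(1-2t)\big[(1-t)^2\phi(t)-t^2\phi(1-t)\big]=0 .
\]
Taking $t=0$ and then $t=1/2$ gives $\phi(0)=\psi(0)=0$. Therefore $\phi=t^2(A_0+A_1q+A_2q^2)$. After subtracting the known solution we may assume $A_0=0$. At $(1,t,-t)$ we then get
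\[
\psi(1)t^4+(1-t^2)(\phi(t)+\phi(-t))+\psi(t)\sR(t,-t)+\psi(-t)\sR(-t,t)=0 .
\]
Here $\sR(t,-t)=-4t+O(t^2)$, and $\sR(1,-1)=\sR(-1,1)=1$. The coefficient of $t^2$ gives $\psi'(0)=0$, so $\psi=\psi(1)t^2$. Taking $t=1$ gives $3\psi(1)=0$. Thus $\psi=0$ and $\phi$ is odd, which forces $A_2=A_1=0$.
\end{proof}

\subsection{Third step: solving for the weight}

\begin{proposition}\label{exact}
There is a weight $m_*=O(\min_j\rho_j^2)$ with $Q_{m_*}(U,U)=LU$. If $\gamma=2$, it satisfies the hypotheses of Proposition \ref{avg} with $C=0$.
\end{proposition}

\begin{proof}
We have $LU=(r^\gamma+\beta r-\beta(7-\gamma))U$. By \eqref{lap} it suffices to solve $I[m_*]=g_*$, where
\[
g_*:=\frac1\pi\left(\frac{(\sigma-1)^{6-\gamma}}{\Gamma(7-\gamma)}+\beta\frac{(\sigma-1)^5}{5!}-\beta(7-\gamma)\frac{(\sigma-1)^6}{6!},\ 0\right).
\]
Since $\langle LU,U\rangle=0$, we have $\mathfrak e(g_*)=0$.

Call a pair $g=(g_2,g_4)$ of smooth real functions on $(1,\infty)$ \emph{tame} if $g=O(\sigma-1)$ near $1$ and $g=O(\sigma^6)$ near $\infty$. Let $Eg$ be the sum of the three cyclic relabellings of $g_2\chi_2+g_4\chi_4$. For tame $g$ this is a weight of size $O(\min_j\rho_j^2)$. By \eqref{chi},
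\[
I[Eg]=g+Kg,
\]
where $Kg$ is the contribution of the two other relabellings. In the variable $\rho=1/(1+\sigma)$, $K$ is an integral operator whose kernel $k(\rho_3,\rho_1)$ is supported in
\begin{equation}\label{supp}
\tfrac12-\tfrac34\rho_1\le\rho_3\le\tfrac12-\tfrac14\rho_1 .
\end{equation}
For $\rho_3<1/2$, the function $(\frac12-\rho_1)k$ is smooth up to $\rho_1=1/2$. So $Kg$ is smooth, and it vanishes for $\rho<1/8$.

To study $Kg$ near $\sigma=1$, substitute $s_1=(\sigma-1)y$. Then $2/3\le y\le2$ on \eqref{supp}, and the coordinates $(1/\sigma,\tau)$ belonging to side $1$ are smooth functions of $(\sigma,y)$ up to $\sigma=1$. Also $\kappa_\ell p^4$ is a polynomial divisible by $\sigma-1$. Hence $Kg$ is tame. If $\sigma^{-6}g$ is smooth in $1/\sigma$ at infinity, the same substitution shows that $Kg/(\sigma-1)$ is smooth up to $\sigma=1$.

By \eqref{supp}, $K^2g$ is supported in $I_0:=\{1/8\le\rho\le15/32\}$. Also $K$ acts compactly on $L^2(I_0)$, with values in $\mathcal D:=C_c^\infty((1,\infty);\R^2)$. Let $\mathcal V\subset\mathcal D$ be the set of marginals of compactly supported weights; it contains $(1+K)\mathcal D$.

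Suppose that $g\in\mathcal D$ and $K^2g=(1+K)g'$ with $g'\in L^2(I_0)$. Then $g'\in\mathcal D$, and
\[
g=(1+K)(g-Kg+g')\in\mathcal V .
\]
By the Fredholm alternative, $\mathcal V$ therefore contains the common kernel of finitely many distributions. So $\mathcal V$ is the common kernel of the distributions that annihilate it. By Lemma \ref{ann} and the energy cancellation, $\mathcal V=\mathcal D\cap\ker\mathfrak e$.

Now $I[E(g_*-Kg_*)]=g_*-K^2g_*$, and $\mathfrak e$ annihilates both the left side and $g_*$. Hence $K^2g_*=I[m']$ for a compactly supported weight $m'$. Take $m_*=E(g_*-Kg_*)+m'$. When $\gamma=2$, $g_*$ is a polynomial of degree six divisible by $\sigma-1$. The required boundary regularity then follows from that of $\chi_\ell$ and $Kg_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leray}]
Propositions \ref{exact} and \ref{avg} give the self-similar solution $u_*$ and the averaging claim. Let $\gamma=2$, and take $u$ from Proposition \ref{trunc}, with $\alpha<1/4$. The norm $\|u_*(t)\|_{\dot H^{1/2}}$ is constant, and $\|u_*(t)\|_{L^2}\asymp(T_*-t)^{1/4}$. For $v=u-u_*$, Young's inequality gives
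\[
\|B_{m_*}(u_*,v)\|_{\dot H^{-1}}\lesssim\|u_*\|_{L^2}\|v\|_\W,\qquad\|B_{m_*}(v,v)\|_{\dot H^{-1/2}}\lesssim\|v\|_\W\|v\|_{\dot H^{1/2}} .
\]
Duhamel's formula, \eqref{close} and the inequality $T_*-t'\ge t-t'$ yield
\[
\|v(t)\|_{\dot H^{1/2}}\lesssim1+\int_0^t(t-t')^{-1+\alpha}\big(1+\|v(t')\|_{\dot H^{1/2}}\big)dt' .
\]
By Gronwall's inequality for integrable kernels, $v$ is bounded in $\dot H^{1/2}$ on $[0,T_*)$.
\end{proof}

\section{Blowup for weights close to one}

From now on $1<\gamma<5/2$. By Propositions \ref{avg} and \ref{trunc}, Theorem \ref{main} reduces to the following statement.

\begin{theorem}\label{dss}
For every $\eps>0$ there are a weight $m$, with $m-1\in C_c^\infty(\T)$ and $|m-1|\le\eps$, and a solution $u_*$ of \eqref{eq} satisfying the hypotheses of Proposition \ref{trunc}.
\end{theorem}

\subsection{First step: function spaces}

Let $\cH$ be the complex admissible tangent fields in $H^2(S^2)$, and let $\varpi(r):=r^{\gamma-4}(1+r)^{-3}$. Let $X$ be the space of continuous $f:(0,\infty)\to\cH$ with
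\[
\|f\|_X:=\sup_r\|f(r)\|_\cH/\varpi(r)<\infty .
\]
Since $\gamma>1$, $X$ embeds in $L^1(\R^3)$. Let $X_1:=L^1(dr/(r\varpi);\cH)$. The operator
\[
L^{-1}g(r):=\beta^{-1}r^{\gamma-4}\int_r^\infty e^{(r^\gamma-y^\gamma)/(\beta\gamma)}y^{3-\gamma}g(y)\,dy
\]
is a right inverse of $L$, and is a left inverse on $U$ and on compactly supported smooth fields. It is bounded from $X_1$ to $X$, and from $r^\gamma X$ to $X$. Put
\[
\|\mu\|_*:=\int_\T|\mu|\,p^{\gamma-3}d\sigma d\tau\lesssim\|\mu\|_\infty .
\]
The integral of $p^{\gamma-3}$ converges at $\sigma=\infty$ because $\gamma<5/2$, and at the other two corners because $\gamma>1$.

\begin{lemma}\label{ops}
Let $\mu$ be bounded and measurable.
\begin{itemize}
\item[(i)] $\|L^{-1}Q_\mu(f,g)\|_X\lesssim\|\mu\|_*\|f\|_X\|g\|_X$.
\item[(ii)] $L^{-1}Q_\mu(U,\cdot)$ is compact on $X$.
\item[(iii)] If $\mu$ is replaced by $\mu s_1^{ia}s_2^{ib}$, with $a,b$ real, the norm of this operator tends to zero as $|a|+|b|\to\infty$.
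\end{itemize}
\end{lemma}

\begin{proof}
Infinitesimal rotations act on $\B_s$ by the Leibniz rule, and each $\theta_j$ is uniformly distributed on $S^2$ when $(\omega,e)$ is. By H\"older's inequality and Sobolev embedding, $\B_s:\cH\times\cH\to\cH$ is bounded uniformly in $s$. As $\max(s_1,s_2)\ge1/2$, we get
\[
\|Q^s(f,g)(r)\|_\cH\lesssim p^{\gamma-3}r^\gamma\varpi(r)\|f\|_X\|g\|_X,
\]
which proves (i).

Since $\theta_1=(\omega-s_2\theta_2)/s_1$ and $Y_2$ is polynomial, $\B_s(Y_2,\cdot)$ is a finite sum of compositions of polynomial multipliers with the mean over the circle $\{\theta:\theta\cdot\omega=c_2\}$. The eigenvalues of this mean are Legendre polynomials at $c_2$, which tend to zero locally uniformly in $|c_2|<1$. So $\B_s(Y_2,\cdot)$ is compact on $\cH$ and is norm continuous in $s$.

After conjugation by $\varpi$, the operator $L^{-1}Q^s(U,\cdot)$ has the form
\[
v\mapsto\int_0^\infty k_s(r,y)\B_s(Y_2,v(y))\,dy .
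\]
By the exponential decay of $F$, the map $(s,r)\mapsto k_s(r,\cdot)\in L^1(dy)$ is continuous on $\T\times[0,\infty]$. Hence $L^{-1}Q^s(U,\cdot)$ is compact and norm continuous in $s$, and its norm $O(p^{\gamma-3})$ is integrable. Thus $L^{-1}Q_\mu(U,\cdot)$ is a Bochner integral of compact operators, which gives (ii). The Riemann-Lebesgue lemma for Bochner integrals gives (iii).
\end{proof}

\subsection{Second step: networks}

A \emph{triple} is an $\bn=(n_1,n_2,n_3)$ of distinct non-zero integers with sum zero. A \emph{network} is a family $M=(M_\bn)$ of smooth complex functions on $\T$, indexed by triples, with the following properties: $\sum_\bn\|M_\bn\|_\infty<\infty$; $M_{-\bn}=\overline{M_\bn}$; and $M$ is invariant under simultaneous permutations of the indices and the sides. A \emph{test network} has finitely many non-zero entries, all in $C_c^\infty(\T)$. Any choice of one entry $M_\bn\in C_c^\infty(\T)$ generates a test network.

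Let $\X$ be the real Banach space of $W=(W_n)\in\ell^1(\Z;X)$ with $W_{-n}=\overline{W_n}$. We call $n$ the \emph{channel} of $W_n$. Define
\[
\Q_M(V,W)_n:=\sum_{\bn:\,n_3=-n}Q_{M_\bn}(V_{n_1},W_{n_2}),\qquad\langle V,Z\rangle:=\sum_n\langle V_{-n},Z_n\rangle .
\]
The map $\Q_M$ is symmetric, and the energy cancellation gives
\begin{equation}\label{neten}
2\langle\Q_M(W,V),W\rangle=-\langle\Q_M(W,W),V\rangle .
\end{equation}

Call $n$ \emph{active} if $|n|\notin\{0,10,10^2,10^3,\dots\}$. List the active integers from $2$ onwards as $a_1<a_2<\cdots$, and put
\[
\bn^j:=(a_{j+1}-a_j,\ a_j,\ -a_{j+1}),\qquad t_j:=2^{-j^2}.
\]
The entries of these triples are active. The triples $\pm\bn^j$ link all active integers into one connected set, since they include $(1,2,-3)$ and $(1,3,-4)$, and each $\bn^j$ contains $1$ or $2$.

Define $x_n\ge0$ by $x_n^2=\sum t_j^2$, the sum being over those $j$ for which $n$ or $-n$ occurs in $\bn^j$. Then $x_n>0$ exactly when $n$ is active, and $\sum x_n<\infty$. Let $M^0$ be generated by the entries
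\[
M^0_\bn:=\frac{t_j^2}{2x_{n_1}x_{n_2}x_{n_3}}\,m_*\qquad\text{for }\bn=\bn^j .
\]
For $j\ge2$ the coefficient is $O(t_j/t_{j-1})$, so $M^0$ is a network. By Proposition \ref{exact}, $W^0:=(x_nU)_n$ satisfies $LW^0=\Q_{M^0}(W^0,W^0)$. The same equation holds for every network in
\[
\mathfrak M:=\{M^0+M':\ M'\text{ a test network},\ \Q_{M'}(W^0,W^0)=0\}.
\]
By Lemma \ref{ops}, $\mathcal K_M:=2L^{-1}\Q_M(W^0,\cdot)$ is compact on $\X$.

\begin{proposition}[Non-degeneracy]\label{nondeg}
There are $M\in\mathfrak M$ and test networks $M^1,\dots,M^d$ such that the following map from $\X\times\R^d$ to $\X$ is onto:
\begin{equation}\label{lin}
(V,y)\mapsto V-\mathcal K_MV-\sum_iy_iL^{-1}\Q_{M^i}(W^0,W^0).
\end{equation}
\end{proposition}

Varying the network directly reaches only the harmonics $Y_2$ and $Y_4$. The next step provides access to the others.

\subsection{Third step: raising the harmonic}

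Let $\ell\ge2$ be even. Put $z_1=c_1+i\nu_1t$ and $z_2=c_2-i\nu_2t$, and define
\begin{equation}\label{theta}
\Theta_\ell:=\tfrac12\Av z_1^{\ell-1}z_2\big[(1-c_1z_1)(1-c_2z_2+z_2^2)+(1-c_2z_2)(1-c_1z_1+z_1^2)\big],
\end{equation}
where $t$ is the cosine of a uniformly distributed angle. This is a rational function of the three side lengths.

We claim that $\B_s(Y_\ell,Y_2)$ contains no harmonic above $Y_{\ell+2}$, and that the coefficient of $Y_{\ell+2}$ is $C_\ell\Theta_\ell(s)$ with $C_\ell\ne0$. Indeed $\B_s$ is $O(3)$-equivariant, and spin $\ell+2$ is the largest spin in the tensor product of spins $\ell$ and $2$, occurring once. By Schur's lemma, the top component of $\B_s$ is a scalar times a fixed map. On gradients of spherical harmonics, that map multiplies the two harmonics and projects to degree $\ell+2$, so it does not annihilate a pair of Legendre polynomials.

To find the scalar, use the highest weight fields $H_\ell(\theta)=(\zeta\cdot\theta)^{\ell-1}P_\theta\zeta$, with $\zeta=e_3+ie_1$. Writing $z=\zeta\cdot\theta$ and $c=e_3\cdot\theta$, we have
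\[
e_3\cdot H_\ell=z^{\ell-1}(1-cz),\qquad e_1\cdot H_\ell=iz^{\ell-1}(1-cz+z^2).
\]
Evaluating at $\omega=e_3$ gives $\B_s(H_\ell,H_2)=\Theta_\ell H_{\ell+2}$, and the claim follows.

\begin{lemma}\label{raise}
Let $g,\tilde g:(0,\infty)\to\C$ be locally bounded and measurable, and put
\[
\Phi(a,b,c):=\Theta_\ell(c,a,b)\,g(b)+\Theta_\ell(c,b,a)\,\tilde g(a).
\]
Suppose that
\begin{equation}\label{null}
\iiint\mu(a,b,c)\,v(c)F(a)F(b)\,\Phi(a,b,c)\,abc\,da\,db\,dc=0
\end{equation}
for all $v\in C_c^\infty(0,\infty)$ and all $\mu\in C_c^\infty(\T)$ with $I[\mu]=0$. Then $g=\tilde g=0$ almost everywhere.
\end{lemma}

\begin{proof}
Use the coordinates $(c,\sigma,\tau)$, in which $F(a)F(b)abc\,da\,db\,dc=\frac12c^{11}e^{-c\sigma}p^4\,dc\,d\sigma d\tau$. Take $\mu=\mu_0-I_2[\mu_0]\chi_2-I_4[\mu_0]\chi_4$ with $\mu_0$ arbitrary. We find that, almost everywhere,
\begin{equation}\label{span}
\Phi=A_2\kappa_2+A_4\kappa_4,\qquad A_j(c,\sigma):=\int\Phi\chi_jp^4d\tau .
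\end{equation}
This identity is linear in $(g,\tilde g)$ and invariant under dilation. After convolving on the multiplicative group, we may assume that $g,\tilde g$ are smooth.

\emph{Flat triangles.} Expanding \eqref{theta} near $c_1=1$, $c_2=-1$ gives, to leading order,
\[
\Theta_\ell=-\tfrac14\big[(\ell+1)\nu_1^2+(\ell+2)\nu_1\nu_2+3\nu_2^2\big].
\]
So as $c\to a+b$,
\[
\frac{\Theta_\ell(c,a,b)}{(\mathrm{area})^2}\to-\frac{\Xi(a,c)}{(abc)^2},\qquad\Xi(a,c):=(\ell+1)a^2+(\ell+2)ac+3c^2 .
\]
In particular the $A_j$ are continuous up to $\sigma=1$. There $\sP$ and $\sR$ span the same space as $p$ and $p^2$. Dividing \eqref{span} by the squared area and passing to the limit gives
\[
g(b)\,\Xi(a,a+b)+\tilde g(a)\,\Xi(b,a+b)=\alpha_0(a+b)+\alpha_1(a+b)\,ab\qquad(a,b>0)
\]
for some functions $\alpha_0,\alpha_1$. By Lemma \ref{poly}, $g$ and $\tilde g$ are polynomials.

Let $A,\tilde A$ be their coefficients in some degree $k\ge2$. Take the corresponding homogeneous part of the last identity and set $a+b=1$. This gives
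\[
Ab^k\,\Xi(1-b,1)+\tilde A(1-b)^k\,\Xi(b,1)=\alpha_0'+\alpha_1'b(1-b)
\]
with constants $\alpha_0',\alpha_1'$. The values at $b=0,1$ give $\alpha_0'=3A=3\tilde A$, and the derivative at $b=0$ gives $\alpha_1'=(\ell+2-3k)A$. If $A\ne0$, the value at $b=1/2$ gives
\[
2^{1-k}(3\ell+17)=\ell+14-3k .
\]
This is impossible, since $3\ell+17$ is odd. So $g$ and $\tilde g$ have degree at most one.

\emph{A pole.} Fix $c=1$ and $a+b=\sigma>1$. Then \eqref{span} is an identity between rational functions of $b$. At $b=0$, the functions $\kappa_2,\kappa_4$ have poles of order at most three. So does $\Theta_\ell(1,b,a)$, because there $c_1,z_1$ stay bounded and \eqref{theta} is cubic in $c_2,z_2=O(1/b)$.

In $\Theta_\ell(1,a,b)$, on the other hand, both $c_1$ and $c_2$ have simple poles, and $z_j\sim c_j(1+t)$ for a suitable choice of the sign of $t$. Thus
\[
\Theta_\ell(1,a,b)\sim-c_1^{\ell+1}c_2^3\,\Av t(1+t)^{\ell+2},
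\]
and the average is positive. This is a pole of order $\ell+4$. Since $\deg g\le1$, we must have $g=0$. By symmetry $\tilde g=0$.
\end{proof}

\subsection{Fourth step: removing the cokernel}

We now prove Proposition \ref{nondeg}. For $M\in\mathfrak M$, let $\cC(M)$ be the space of $\cZ\in\X^*$ such that
\begin{equation}\label{coker}
\cZ=\cZ\circ\mathcal K_M,\qquad\cZ\big(L^{-1}\Q_{M'}(W^0,W^0)\big)=0\quad\text{for all test networks }M' .
\end{equation}
The range of $1-\mathcal K_M$ is closed and of finite codimension. So $\cC(M)$ is finite-dimensional, and it suffices to find $M$ with $\cC(M)=0$.

Since $L^{-1}:X_1\to X$ is bounded, we can write $\cZ(L^{-1}g)=\langle g,Z\rangle$ for $g\in\ell^1(\Z;X_1)$. Here $Z_n=\overline{Z_{-n}}$ takes values in $\cH^*$, and
\[
Z_n=\sum_\ell z_{n,\ell}(r)Y_\ell,\qquad|z_{n,\ell}(r)|\lesssim_\ell r^{1-\gamma}(1+r)^3 .
\]
Each $Q^s(U,V_n)$ lies in $X_1$. The first condition in \eqref{coker} therefore reads
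\begin{equation}\label{weak}
\cZ(V)=2\langle\Q_M(W^0,V),Z\rangle,
\end{equation}
where the right side is an absolutely convergent sum over triples and integral over shapes. In particular $Z=0$ implies $\cZ=0$. If $V$ is smooth and compactly supported in $r$ and $n$, the left side equals $\langle LV,Z\rangle$. No triple contains $0$, so $Z_0=0$.

\emph{Low harmonics.} Apply the second condition in \eqref{coker} to the network generated by $M'_\bn=\mu$, where all entries of $\bn$ are active. Using both $\mu$ and $i\mu$, and then \eqref{lap}, we obtain the hypothesis of Lemma \ref{ann}. The components of $\zeta_j$ are
\[
\frac{\|Y_\ell\|_{L^2}^2}{x_{n_j}}\int_0^\infty e^{-\sigma r}r^{12}z_{n_j,\ell}(r)\,dr,\qquad\ell=2,4 .
\]
By that lemma and the injectivity of the Laplace transform, $z_{n_j,2}=Cx_{n_j}F$ and $z_{n_j,4}=0$, with $C$ independent of $j$. By connectedness, $C$ is the same for all active channels, and hence it is real.

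For an inactive channel $n=10^j$ use the triple $(1,n-1,-n)$. Its only outputs are in the channels $\pm n$, and by \eqref{chi} the marginals $I[\mu]$ are arbitrary test functions. So $z_{\pm n,2}=z_{\pm n,4}=0$. We conclude that, for every $M\in\mathfrak M$ and $\cZ\in\cC(M)$,
\begin{equation}\label{split}
Z=CW^0+Z',\qquad Z'\text{ contains only the harmonics }Y_6,Y_8,\dots .
\end{equation}

\emph{High harmonics.} Call $M\in\mathfrak M$ \emph{minimal} if $\dim\cC(M)$ is as small as possible. Let $M$ be minimal, and let $M_t=M+tM'\in\mathfrak M$ for a fixed test network $M'$. Unit vectors $\cZ_t\in\cC(M_t)$ satisfy $\cZ_t=\cZ_t\circ\mathcal K_M+O(t)$. By compactness, their distance from $\cC(M)$ tends to zero with $t$. So a fixed projection onto $\cC(M)$ is injective on $\cC(M_t)$ for small $t$. By minimality it is bijective. Thus $M_t$ is minimal for small $t$, and every element of $\cC(M)$ is a limit of elements of $\cC(M_t)$.

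Suppose that $Z'\ne0$ for some minimal $M$ and some $\cZ\in\cC(M)$. Among all such pairs, choose one for which the lowest harmonic $Y_{\ell+2}$ occurring in $Z'$ is as low as possible. Then $\ell\ge4$, and $z_{n,\ell+2}\ne0$ for some $n\neq0$.

Let $k$ be a power of ten so large that no non-zero entry of $M$ involves $\pm k$, the integer $n':=-n-k$ is active, and $(n,n',k)$ is a triple. Let $M'$ be generated by $M'_{(n,n',k)}=\mu$, where $\mu\in C_c^\infty(\T)$ and $I[\mu]=0$. By \eqref{lap} and $x_k=0$, we have $\Q_{M'}(W^0,W^0)=0$. So $M_t\in\mathfrak M$, and we may choose $\cZ_t\in\cC(M_t)$ tending to $\cZ$.

Let $V_k=v(r)Y_\ell$ and $V_{-k}=\overline{V_k}$, with $v\in C_c^\infty((0,\infty);\C)$, and let the other components of $V$ vanish. Equation \eqref{weak} for $M_t$ gives
\[
\langle LV,Z_t\rangle=2t\,\langle\Q_{M'}(W^0,V),Z_t\rangle .
\]
The left side vanishes, by \eqref{split} and the choice of $\ell$, because $M_t$ is minimal and $k$ is inactive. Dividing by $t$ and letting $t\to0$ gives $\langle\Q_{M'}(W^0,V),Z\rangle=0$.

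The part $CW^0$ of $Z$ contributes nothing to this, by \eqref{neten}. From $Z'$, only the harmonic $Y_{\ell+2}$ in the channels $\pm n,\pm n'$ contributes. Using $v$ and $iv$, we obtain \eqref{null} with
\[
g(b)=\frac{x_n\,b\,z_{n',\ell+2}(b)}{F(b)},\qquad\tilde g(a)=\frac{x_{n'}\,a\,z_{n,\ell+2}(a)}{F(a)} .
\]
Since $x_{n'}>0$, Lemma \ref{raise} gives $z_{n,\ell+2}=0$, a contradiction.

\emph{The energy direction.} So for minimal $M$ we have $Z=CW^0$. By \eqref{weak}, \eqref{neten} and the equation for $W^0$,
\[
0=C\big(\langle LV,W^0\rangle+\langle LW^0,V\rangle\big)=C\,\langle(L+L^*)W^0,V\rangle
\]
for all test fields $V$. By \eqref{adj}, $(L+L^*)W^0\neq0$, so $C=0$. Hence $\cC(M)=0$, and Proposition \ref{nondeg} is proved.

\subsection{Fifth step: encoding the network in one weight}

We now prove Theorem \ref{dss}. Take $M,M^1,\dots,M^d$ from Proposition \ref{nondeg}, and fix $\delta>0$ with
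\[
\delta\sum_\bn\Big(\|M_\bn\|_\infty+\sum_i\|M^i_\bn\|_\infty\Big)\le\eps .
\]
Discard all but finitely many entries of $M$, respecting the symmetries, and multiply the rest by a symmetric cutoff with values in $[0,1]$. This gives a test network $\tilde M$ with $\sum_\bn\|\tilde M_\bn-M_\bn\|_*$ as small as we wish. For $|y_i|\le1$ and $N>0$, put
\[
M^y:=\tilde M+\sum_iy_iM^i,\qquad m:=1+\delta\sum_\bn M^y_\bn\,\rho_1^{-iNn_1}\rho_2^{-iNn_2}\rho_3^{-iNn_3}.
\]
The symmetries of a network make $m$ real and symmetric. Clearly $m-1\in C_c^\infty(\T)$ and $|m-1|\le\eps$.

We seek a solution of the form
\begin{equation}\label{ansatz}
\hat u_*(t,\xi)=i\delta^{-1}\lambda(t)^{\gamma-4}\sum_{n\in\Z}|\xi|^{iNn}W_n(\xi/\lambda(t)),\qquad W\in\X .
\end{equation}
Such a field lies in $C([0,T_*);\W)$, where $T_*=1/(\beta\gamma)$. It is discretely self-similar with $\Lambda=e^{2\pi/N}$. As in \eqref{prof}, it solves \eqref{eq} at each $\xi\ne0$, and so is a mild solution, provided that
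\begin{equation}\label{sys}
W_n=\sum_{k+l=n}L^{-1}Q_{\mu_{kl}}(W_k,W_l)\qquad(n\in\Z),
\end{equation}
where
\[
\mu_{kl}:=\delta^{-1}m\,s_1^{iNk}s_2^{iNl}=\delta^{-1}s_1^{iNk}s_2^{iNl}+\sum_\bn M^y_\bn\,s_1^{iN(k-n_1)}s_2^{iN(l-n_2)} .
\]
The terms with $(n_1,n_2)=(k,l)$ add up to $L^{-1}\Q_{M^y}(W,W)$. So \eqref{sys} has the form
\[
W=L^{-1}\Q_{M^y}(W,W)+\mathcal E_{N,y}(W,W),
\]
where $\mathcal E_{N,y}$ is a symmetric bilinear map on $\X$ that is affine in $y$. By Lemma \ref{ops}(i), it is bounded uniformly in $N$ and $\tilde M$.

Every term of $\mathcal E_{N,y}(W^0,\cdot)$ carries a factor $s_1^{iNa}s_2^{iNb}$ with $(a,b)\in\Z^2\setminus\{0\}$. For the term coming from the true nonlinearity, this holds because $x_0=0$. By Lemma \ref{ops}(iii) and $\sum x_k<\infty$, for fixed $\tilde M$ we have
\[
\|\mathcal E_{N,y}(W^0,\cdot)\|_{\X\to\X}\to0\qquad\text{as }N\to\infty,
\]
uniformly in $|y_i|\le1$.

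With $W=W^0+V$, consider the map
\[
(V,y)\mapsto W-L^{-1}\Q_{M^y}(W,W)-\mathcal E_{N,y}(W,W).
\]
Its second derivatives on the unit ball are bounded uniformly in $N$ and $\tilde M$. Choose $\tilde M$ close to $M$, and then $N$ large. Its value at the origin is then as small as we wish, and its derivative there is as close as we wish to \eqref{lin}. The map \eqref{lin} is onto with finite-dimensional kernel, so it has a bounded right inverse. The contraction mapping theorem on the range of this right inverse gives a solution of \eqref{sys} with $(V,y)$ as small as we wish.

It remains to check that $u_*\ne0$. By \eqref{ansatz} and the Riemann-Lebesgue lemma,
\[
-i\delta\,\langle\hat u_*(0),r^{-iN}U\rangle=x_1\langle U,U\rangle+o_{N\to\infty}(1)+O(\|V\|_\X),
\]
which is non-zero for our choices. This proves Theorem \ref{dss}, and with it Theorem \ref{main}. \qed

\end{document}
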